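\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{thmIntr}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem*{remIntr}{Remark}

\newcommand{\mS}{{\mathbb S}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Torsion exponents of the motivic sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ananyevskiy, Levine and Panin proved a rational motivic version of Serre's finiteness theorem. We prove an integral version, uniform in the field and the weight, with an asymptotically optimal bound. The least integer $\ee(n)$ that annihilates the kernel and cokernel of $\pi_n(\mS_k)_*\to\pi_n(H\Z)_*$ for all fields $k$ satisfies $\log\ee(n)\sim n$, and its $p$-adic valuation is $O((1+\log_pn)^4)$. The latter estimate also improves the known sublinear bound for the classical stable stems.
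\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

By Serre's finiteness theorem, the unit map from the sphere spectrum $S$ to the integral Eilenberg--MacLane spectrum is an isomorphism on homotopy groups modulo finite groups. For the motivic sphere spectrum $\mS_k$ over a field $k$, one looks at the homotopy sheaves $\pi_n(\mS_k)_*=\bigoplus_b\pi^{\A^1}_{n+b,b}(\mS_k)$. Ananyevskiy, Levine and Panin \cite{ALP} proved that the minus part $\pi_n(\mS_k^-)_*$ is torsion for $n>0$. The plus part is rationally motivic cohomology, by a theorem of Cisinski--D\'eglise. So their result says that the Hurewicz map
\[
u_n\colon\pi_n(\mS_k)_*\to\pi_n(H\Z)_*
\]
has torsion kernel and cokernel for $n>0$. They asked whether $\pi^{\A^1}_{a,b}(\mS_k)$ has bounded exponent for $a>b\ge0$. We bound the torsion for all fields and all weights at once, and determine how the best bound grows.

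\begin{thmIntr}
For $n\ge1$ there is a least positive integer $\ee(n)$ that annihilates the kernel and the cokernel of $u_n$ for every field $k$. It has the following properties.
\begin{enumerate}
\item A prime $p$ divides $\ee(n)$ if and only if $p\le n+2$. If $n<p(p-2)$, then $p^2$ does not divide $\ee(n)$.
\item $v_p(\ee(n))\le C(1+\log_pn)^4$ for an absolute constant $C$.
\item $\log\ee(n)=\sum_{p\le n+2}\log p+O(\sqrt n)$. In particular $\log\ee(n)\sim n$.
\end{enumerate}
\end{thmIntr}

\begin{remIntr}
It follows that $\ee(n)$ annihilates $\pi_n(\mS_k^-)_*$, and that $\ee(a-b)$ annihilates $\pi^{\A^1}_{a,b}(\mS_k)$ for $a>b\ge0$. The field may be formally real or of infinite cohomological dimension, and its characteristic is not inverted. We do not know the best power of the logarithm in (2); it is at least $1$.
\end{remIntr}

Away from the characteristic, the question of \cite{ALP} was answered affirmatively by Ananyevskiy--Elmanto--R\"ondigs--Yakerson \cite[Theorem A.2]{AERY}. Their proof, like ours, uses the computation of the $\eta$-inverted sphere by Bachmann \cite{Bac18} and Bachmann--Hopkins \cite{BH20}. Kylling--Wilson \cite[\S8]{KW} gave explicit bounds for the $(p,\eta)$-completed sphere. The $p$-adic valuations of these bounds grow at least linearly in $n$, and at $p=2$ they also depend on the weight and the field. For large classes of fields, Bachmann--Burklund--Xu \cite{BBX} express the completed stems through the synthetic stems and Milnor--Witt $K$-theory. Bachmann--Hopkins \cite{BH26} have recently computed the stems completed at the characteristic, and have proved the Hopkins--Morel isomorphism there. We need their preprint only for $p$-torsion in characteristic $p$.

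Since $\pi_{n,0}(\mS)(\C)=\pi_nS$ by \cite{Lev14}, any bound for $\ee(n)$ bounds the exponent of the classical stable stems. The best previous result we know of in that case is Burklund's \cite{Bur}: the $p$-primary part of $\pi_nS$ has exponent $p^{o(n)}$. So we first need a new result in topology.

\begin{thmIntr}
Let $Z$ be a connective $p$-local spectrum, $\ell\ge1$ and $n<p^\ell$. Every element of $\pi_nZ$ of Adams--Novikov filtration greater than $\ell$ is annihilated by $p^{2\ell^4}$. If $n>0$, then $p^{4\ell^4}$ annihilates $\pi_nS_{(p)}$.
\end{thmIntr}

As in \cite{Bur}, we control low filtrations by Adams operations. In high filtrations Burklund uses the nilpotence theorem. We use instead two ingredients of its proof \cite{DHS}, Ravenel's spectra $X(m)$ and the James filtration, and combine them with the transfer of Becker--Gottlieb \cite{BG}. This is done in \S\ref{sec:top}. In \S\ref{sec:hyp} we carry the estimate over to $\SH(k)$, where it bounds the multiples of the hyperbolic form. The remaining $2$-torsion is treated in \S\ref{sec:witt} by $C_2$-equivariant methods, and the main theorem is deduced in \S\ref{sec:main}.

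\section{Preliminaries}

Motivic spectra are defined over a perfect field, the prime field unless another is named. We write $\pi_{a,b}(A)(k)$ for the sections of a homotopy sheaf over an extension field $k$, and put $\pi_n(A)_b=\pi_{n+b,b}(A)$. We call $A$ \emph{$c$-connective} if $\pi_n(A)_*=0$ for $n<c$. Strictly $\A^1$-invariant sheaves are unramified, and homotopy sheaves commute with essentially smooth base change. It is therefore enough to prove our bounds on sections over fields. All implied constants are absolute.

\begin{definition}
In $\pi_{0,0}(\mS)(k)=GW(k)$ put $h=1+\langle-1\rangle$ and $\omega=2-h=-\eta[-1]$; see \cite{Mor12}. Then $h\eta=h\omega=0$, $h^2=2h$ and $\omega^2=2\omega$.
\end{definition}

\begin{definition}
Let $f_q$ and $s_q$ be the effective covers and the slices. For a prime $p$ and $N,m\ge1$ put
\[
W_NA=f_1A/f_NA,\qquad Q_N=\mS/f_N\mS,\qquad Q_{N,m}=Q_N/p^m.
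\]
Let $I$ be the fiber of $\mS\to MGL$, and $I^s$ its $s$-th smash power. Let $C_q^\bullet$ be the part of internal degree $2q$ of the normalized cobar complex of $(MU_*,MU_*MU)$, with cohomology $\Ext^{s,2q}$.
\end{definition}

The spectrum $MGL$ is obtained from $\mS/\eta$ by attaching finitely many cells $\Sigma^{2q,q}\mS$ for each $q\ge2$. Thus $I^s$ has cells $\Sigma^{2q-s,q}\mS$ with $q\ge s$, and $I^s\wedge MGL$ is the corresponding sum of suspensions of $MGL$. We collect some known results.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item \textup{(\cite{Lev08,Hoy,BH26}; see also \cite[\S2]{RSO}.)} For polynomial generators $x_i$ of $MU_*$ one has $MGL/(x_1,x_2,\dots)\cong H\Z\cong s_0\mS$. Consequently $\pi_{2q-s,q}(I^s\wedge MGL)(k)=C_q^s$ and
\begin{gather*}
s_q(I^s\wedge MGL)\cong\Sigma^{2q-s,q}H\Z\otimes C_q^s,\\
s_q\mS\cong\Sigma^{2q,q}H\Z\otimes C_q^\bullet\cong\textstyle\bigoplus_s\Sigma^{2q-s,q}H(\Ext^{s,2q}).
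\end{gather*}
\item \textup{(\cite[Proposition 4]{Bac17}.)} Each $f_q$ preserves $c$-connective spectra.
\item \textup{(\cite{Rav}, \cite[\S2]{Bur}.)} For $q>0$ the group $\Ext^{s,2q}_{(p)}$ is finite and annihilated by $p^{v_p(q)+2}$. It vanishes unless $p-1$ divides $q$ and $1\le s\le q/(p-1)$. For odd $p$ and $q=j(p-1)$ with $0<j<p$, it is $\Z/p$ if $s=1$ and zero otherwise.
\end{enumerate}
\end{theorem}

The next lemma is a quantitative form of the relation between slices and $\eta$-completion found in \cite{RSO}.

\begin{lemma}\label{lem:tail}
Let $n\ge0$.
\begin{enumerate}
\item $f_NMGL$ is $N$-connective for all $N$.
\item $f_N(\mS/\eta)$ is $(n+1)$-connective for $N\ge3n+2$.
\item For $N\ge3n+5$ we have $\pi_n(f_N\mS)_*\cong\pi_n(f_N(\mS[\eta^{-1}]))_*$. In particular $h$ annihilates this sheaf.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $E_i=MGL/(x_1,\dots,x_i)$. We show that all $f_NE_i$ are $N$-connective. This is clear for $N\le0$. For $N>0$, the fiber $\Sigma^{2i,i}f_{N-i}E_{i-1}$ of $f_NE_{i-1}\to f_NE_i$ is $N$-connective by induction on $N$, and the colimit of the $f_NE_i$ is $f_NH\Z=0$.

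(2) Put $C=\mS/\eta$. The bottom cell of $I^2$ maps to $\mS$ by $\eta^2$, which is zero on $C$. So $I^2\wedge C\to C$ factors through $P\wedge C$, where $P=I^2/\Sigma^{2,2}\mS$ is $1$-connective. Hence $I^{2n+2}\wedge C\to C$ factors through an $(n+1)$-connective spectrum. By Theorem~\ref{thm:known}(2), it induces zero on $\pi_if_N$ for $i\le n$. By (1), $f_N(I^s\wedge MGL\wedge C)$ is $(N-s)$-connective, and $N-s>n$ for $s\le2n+1$. So the same map is surjective on $\pi_if_N$ for $i\le n$.

(3) By (2), the map $\eta\colon\Sigma^{1,1}f_M\mS\to f_{M+1}\mS$ is an isomorphism on $\pi_n$ for all $M\ge N$.
\end{proof}

\begin{lemma}\label{lem:split}
Let $p^m>2$. Suppose that $k$ contains all roots of $X^2+1$ and of $X^{p^m}-1$. Then $\pi_{*,*}(\mS/p^m)(k)\to\pi_{*,*}(H\Z/p^m)(k)$ is a split surjection of $\Z/p^m$-modules.
\end{lemma}

\begin{proof}
The Moore spectrum $\mS/p^m$ has a unital multiplication and is annihilated by $p^m$. Suppose $\operatorname{char}k\ne p$, and let $\zeta$ be a primitive $p^m$-th root of unity. Since $\langle-1\rangle=1$, we have $p^m[\zeta]=0$ in $K_1^{MW}(k)$. So $[\zeta]$ lifts to a class $\tau\in\pi_{0,-1}(\mS/p^m)(k)$. By the norm residue theorem \cite{Voe}, the products $\tau^c[a_1]\cdots[a_j]$ generate $\pi_{*,*}(H\Z/p^i)(k)$ for every $i\le m$. In characteristic $p$ the symbols alone generate \cite{GL}. This proves surjectivity. It also shows that the Bocksteins for coefficients up to $\Z/p^m$ vanish, so the target is a free $\Z/p^m$-module.
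\end{proof}

\section{Elements of large Adams--Novikov filtration}\label{sec:top}

In this section spectra are classical and $p$-local, and $\ell\ge1$. For a ring spectrum $E$, let $I_E$ be the fiber of $S\to E$, and let $F^s_E\pi_nZ$ be the image of $\pi_n(I_E^s\wedge Z)$ in $\pi_nZ$.

Let $X(m)$ be the Thom spectrum of $\Omega SU(m)\to BU$. For $p^b\le m<p^{b+1}$ it is a sum of suspensions of a homotopy commutative ring spectrum $T(b)$, which is the bottom summand. One has $T(0)=S$ and $BP_*T(b)=BP_*[t_1,\dots,t_b]$ with $|t_i|=2(p^i-1)$; see \cite[Theorem 6.5.1]{Rav}. The map $X(m)_*X(m)\to H_*X(m)$ is onto \cite[\S1]{DHS}, hence so is $T(b)_*T(b)\to H_*T(b)$. Lifting the generators gives $T(b)_*T(b)=T(b)_*[t_1,\dots,t_b]$.

\begin{lemma}\label{lem:deRham}
Let $(A,\Gamma)$ be a nonnegatively graded Hopf algebroid over $\Z_{(p)}$, with $\Gamma$ a polynomial $A$-algebra on generators of positive even degrees. Suppose that at most $d$ generators have degree $\le2p^\ell$. For every nonnegatively graded comodule $M$, the group $\Ext_\Gamma^{s,t}(A,M)$ is annihilated by $p^{(d+1)\ell}$ if $s>d$ and $t\le2p^\ell$.
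\end{lemma}

\begin{proof}
By the cobar construction, only internal degrees $\le2p^\ell$ matter, and we ignore the others. The de Rham complex $\Omega^\bullet$ of the comodule algebra $\Gamma$ over $A$ is a complex of comodules in cohomological degrees $0,\dots,d$. Each $M\otimes_A\Omega^i$ is a $\Gamma$-module in comodules. It is therefore a retract of an extended comodule and has no higher $\Ext$. So the hypercohomology of $M\otimes_A\Omega^\bullet$ vanishes above degree $d$.

Let $K$ be the cone of $M\to M\otimes_A\Omega^\bullet$. For $s>d$, the group $\Ext^s(A,M)$ is thus a quotient of $\Ext^{s-1}(A,K)$. As a complex of groups, $M\otimes_A\Omega^\bullet$ splits by polynomial degree $j$, and the part with $j=0$ is $M$. On the part of degree $j$, contraction with the Euler vector field is a nullhomotopy of multiplication by $j$. Since $j\le p^\ell$, each of the $d+1$ cohomology comodules of $K$ is annihilated by $p^\ell$.
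\end{proof}

The case $d=1$ has the following topological counterpart.

\begin{lemma}\label{lem:step}
Let $b\ge1$, let $Z$ be connective and let $n<p^\ell$. Then $p^\ell$ annihilates $F^2_{T(b)}\pi_n(T(b-1)\wedge Z)$.
\end{lemma}

\begin{proof}
Put $m=p^b-1$ and $\nu=p^\ell$. We may replace $T(b-1)$ by $X(m)$. Let $B$ be a topological group equivalent to $\Omega S^{2m+1}$, with unit $e\colon pt\to B$. We use spectra parametrized over $B$. We write $S_B$ for the constant sphere and $f_!$ for the left adjoint of pullback along $f$. Smash with the fiberwise Thom spectrum of $\Omega SU(m+1)\to B$ and push forward to a point. This defines an exact functor $\Theta$ which preserves connectivity and satisfies
\[
\Theta(e_!S)=X(m),\qquad\Theta(Y\wedge S_B)=Y\wedge X(m+1)
\]
for every spectrum $Y$.

Let $f\colon J\to B$ be the stage of the James filtration with $\nu$ cells, of dimensions $0,2m,\dots,2m(\nu-1)$. Replace $J$ by a regular neighborhood in some $\R^d$. Let $D$ be the $d$-fold desuspension of the pair $(J,\partial J)$, regarded as a spectrum over $J$. It is $-2m(\nu-1)$-connective, and its pushforward to a point is the dual $J_+^\vee$ of $\Sigma^\infty J_+$. The diagonal $\Delta$, and the collapse onto a tubular neighborhood of the diagonal, give maps over $J\times J$
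\begin{equation}\label{eq:diag}
\Delta_!D\to D\boxtimes S_J\to\Delta_!S_J.
\end{equation}
For $V$ over $B$, let $D*V$ be the pushforward of $D\boxtimes V$ along the map $J\times B\to B$, $(x,y)\mapsto f(x)^{-1}y$. The map $(x,y)\mapsto f(x)^{-1}f(y)$ is constant on the diagonal of $J\times J$. Pushing \eqref{eq:diag} forward along it gives the two middle maps in
\begin{equation}\label{eq:trace}
e_!S\to e_!J_+^\vee\to D*f_!S_J\to e_!\Sigma^\infty J_+\to e_!S.
\end{equation}
The outer maps are induced by $J\to pt$. The composite lies in $\pi_0\Sigma^\infty(\Omega B)_+=\Z_{(p)}$, so it can be computed after pushing forward to a point. There it is the Becker--Gottlieb transfer of $J$ followed by the projection. Hence \eqref{eq:trace} is multiplication by $\chi(J)=\nu$.

The James splitting gives a map $\Sigma^\infty B_+\to S^{2m\nu}$ which is null on $J$. Equivalently, it gives a map $S_B\to\Sigma^{2m\nu}S_B$ which is null on $f_!S_J$. Let $F$ be the fiber of this map. On $H_*B=\Z_{(p)}[x]$ the map is a cap product, sending $x^i$ to $\binom i\nu x^{i-\nu}$. The coefficient is a unit for $\nu\le i<2\nu$. As $B$ is simply connected, the Hurewicz theorem shows that the cofiber of $f_!S_J\to F$ is $(4m\nu-1)$-connective. So the cofiber of $D*f_!S_J\to D*F$ is $(2\nu+1)$-connective, and
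\[
\pi_n(\Theta(D*f_!S_J)\wedge Z)\to\pi_n(\Theta(D*F)\wedge Z)
\]
is injective.

Shearing $J\times B$ shows that $D*S_B=J_+^\vee\wedge S_B$. Thus $\Theta(D*F)\wedge Z$ is the fiber of a map between two spectra of the form $T(b)\wedge Y$. The map $I_{T(b)}\to S$ becomes null after smashing with either of these, so $F^2_{T(b)}$ vanishes on the fiber. Therefore every element of $F^2_{T(b)}\pi_n(X(m)\wedge Z)$ dies in $\Theta(D*f_!S_J)\wedge Z$. By \eqref{eq:trace} it is annihilated by $\nu$.
\end{proof}

Iterating Lemma~\ref{lem:step} alone would double the filtration at each step. Lemma~\ref{lem:deRham} lets us undo the doubling each time.

\begin{theorem}\label{thm:top}
Let $Z$ be connective and $n<p^\ell$. Then $p^{2\ell^4}$ annihilates $F_{MU}^{\ell+1}\pi_nZ$.
\end{theorem}

\begin{proof}
Write $I_b=I_{T(b)}$ and $F_b^s=F^s_{T(b)}\pi_nZ$, and let $1\le b\le\ell$. The quotient $F_b^s/F_b^{s+1}$ is a subquotient of $\Ext^{s,n+s}$ of the comodule $T(b)_*Z$. Lemma~\ref{lem:deRham}, applied for $b+1\le s<2b$, gives
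\[
p^{(b-1)(b+1)\ell}F_b^{b+1}\subset F_b^{2b}.
\]
Next take an element of $\pi_n(I_b^{2i+2}\wedge I_{b-1}^j\wedge Z)$. By Lemma~\ref{lem:step}, $p^\ell$ times its image in $\pi_n(I_b^{2i}\wedge I_{b-1}^j\wedge Z)$ dies after smashing with $T(b-1)$. It therefore lifts to $\pi_n(I_b^{2i}\wedge I_{b-1}^{j+1}\wedge Z)$. Doing this $b$ times gives $p^{b\ell}F_b^{2b}\subset F_{b-1}^b$. Hence
\[
p^{b(b+1)\ell}F_b^{b+1}\subset F_{b-1}^b.
\]
Now $F_0^1=0$ and $\sum_{b=1}^\ell b(b+1)\ell\le2\ell^4$. Finally $F_\ell^s=F^s_{BP}=F^s_{MU}$, because the cofiber of $T(\ell)\to BP$ is $2(p^{\ell+1}-1)$-connective.
\end{proof}

\begin{corollary}\label{cor:stems}
For $0<n<p^\ell$, the group $\pi_nS_{(p)}$ is annihilated by $p^{4\ell^4}$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:known}(3), $\Ext_{(p)}^{s,n+s}$ vanishes for $s=0$ and is annihilated by $p^{\ell+1}$ for $1\le s\le\ell$. Now apply Theorem~\ref{thm:top}.
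\end{proof}

\section{The hyperbolic part}\label{sec:hyp}

In this section motivic spectra are $p$-local. We fix $N\ge1$ and write $W=W_N$ and $L=1+\log_pN$.

\begin{lemma}\label{lem:null}
There are integers $s_0=O(L)$ and $r_0=O(L^4)$, depending only on $p$ and $N$, with the following property. If $k_0$ is $\Q(\sqrt{-1})$ or a finite prime field, then $p^{r_0}$ annihilates the morphism $W(I^{s_0})\to W\mS$ in $\SH(k_0)$.
\end{lemma}

\begin{proof}
Choose $\ell=O(L)$ with $p^\ell>2N+3\ell+3$, and put $s=\ell+1$. Let $K$ be the finite subcomplex of $I^s$ formed by the cells $\Sigma^{2q-s,q}\mS$ with $q<N$. Let $u\colon K\to\mS$ be the canonical map. We write $K^i$ for smash powers and $K^{-i}$ for their duals. Fix $m$ and put $Q=Q_{N,m}$.

\emph{Step 1.} Suppose first that $\operatorname{char}k_0\ne p$. We use the \'etale realization from $\SH(k_0)$ to $p$-complete hypersheaves of spectra on the small \'etale site of $k_0$ \cite{Bac21}. It is symmetric monoidal and preserves colimits. It sends $\Sigma^{2,1}\mS$ to a sheaf with stalk the completed $2$-sphere, and $\Sigma^{0,w}H\Z/p$ to $\mu_p^{\otimes w}$ (see \cite{BEO}). Let $\Phi(A)$ be the fiber of the map from the spectrum of global sections of $A$ to that of its realization. Motivic and \'etale cohomology of $k_0$ with coefficients $\Z/p(w)$ agree in degrees $i\le w$ \cite{Voe}. For $i>w$ the former vanishes, and the latter vanishes for $i>2$, since $\operatorname{cd}_pk_0\le2$. It follows that
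\begin{equation}\label{eq:Phi}
\pi_0\Phi(\Sigma^{2w+c,w}H\Z/p)=0\qquad\text{for all $w$ and all $c<0$.}
\end{equation}

The stalk of the realization of $MGL$ has even cells, so it has a unital map to $MU^\wedge_p$. The stalk of $u$ therefore has Adams--Novikov filtration at least $s$. Apply Theorem~\ref{thm:top} to the $2N$-fold suspension of the dual of the stalk of $K$. It shows that $v=p^{2\ell^4}u$ is null on stalks. Each of the three maps in
\[
K^{-3}\wedge K^3\wedge Q\to K^{-3}\wedge K^2\wedge Q\to K^{-3}\wedge K\wedge Q\to K^{-3}\wedge Q
\]
induced by $v$ thus raises the filtration in the Galois descent spectral sequence. That spectral sequence has only three columns. So the class of $v^{\wedge3}$ in $[K^3,Q]$ realizes to zero, and lifts to $\pi_0\Phi(K^{-3}\wedge Q)$.

If $k_0=\F_p$, let $\Phi(A)$ be the spectrum of global sections of $A$. The lift then exists trivially, and \eqref{eq:Phi} holds by \cite{GL}.

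\emph{Step 2.} Consider the $MGL$-based Adams spectral sequence for $[K,\mS]$. Its $E_2$-term in filtration $i$ is the part with $w=0$ of $\Ext^i$ of the $MU_*MU$-comodule $\bigoplus_w\pi_{2w+i,w}(MGL\wedge K^{-1})(k_0)$. For $i\le4s$, connectivity shows that this comodule vanishes for $w\le-N-3s$. So Lemma~\ref{lem:deRham} applies after a shift, with $\Gamma=BP_*BP$ and $d=\ell$. It shows that $p^{(\ell+1)\ell}$ annihilates the $E_2$-term for $s\le i\le4s$. Put $r=(3s+1)(\ell+1)\ell$. Then $p^ru$ factors through $I^{4s+1}$, hence through a finite subcomplex $K'$ of it. The dual map $\mS\to K^{-1}$ factors through $K^{-1}\wedge K'$.

\emph{Step 3.} All cells of $K^{-4}\wedge K'$ have the form $\Sigma^{2w-1,w}\mS$. By Theorem~\ref{thm:known}(1), $Q$ is a finite extension of spectra $\Sigma^{2q-i,q}H\Z/p$ with $i\ge0$. So $\pi_0\Phi(K^{-4}\wedge K'\wedge Q)=0$ by \eqref{eq:Phi}. By Steps 1 and 2, the class $p^ru\wedge v^{\wedge3}\in[K^4,Q]$ comes from this group, so it is zero. Since $I^{4s}/K^4$ is $N$-effective, $[K^4,Q]=[I^{4s},Q]$. Thus $p^{r_0}$ annihilates $I^{4s}\to Q$, where $r_0=r+6\ell^4$.

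The spectrum $W\mS$ is a finite extension of slices of finite exponent. So for large $m$ it is a retract of $W\mS/p^m$. The map $I\to W\mS$ extends over $Q_N\wedge I$, because $f_N\mS\wedge I$ is $N$-effective. Hence $I^{4s}\wedge I\to W\mS/p^m$ factors through $Q\wedge I$ and is annihilated by $p^{r_0}$. As $[I^{4s+1},W\mS]=[W(I^{4s+1}),W\mS]$, we may take $s_0=4s+1$.
\end{proof}

\begin{theorem}\label{thm:hyp}
Let $n\ge1$. There is $r=O((1+\log_pn)^4)$ such that $p^rh$ annihilates $\pi_i(f_1\mS_{(p)})_*(k)$ for all $i\le n$ and all fields $k$.
\end{theorem}

\begin{proof}
Take $N=3n+5$. By Lemma~\ref{lem:tail}(3) and the relation $h^2=2h$, it suffices to prove the same bound for $\pi_{*,*}(W\mS)(k)$. Choose $t=O(L)$, $t\ge1$, such that $p^t$ annihilates $\Ext^{*,2q}_{(p)}$ for $0<q<N$. The complexes $C_q^\bullet\otimes\Z_{(p)}$ are bounded and free, so $p^t$ is nullhomotopic on them. Put $m=s_0t+r_0+1$.

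Assume first that $k$ satisfies the hypothesis of Lemma~\ref{lem:split}. Put $H=\pi_{*,*}(H\Z/p^m)(k)$ and choose an additive section $H\to\pi_{*,*}(\mS/p^m)(k)$. Classes in $C_q^s=\pi_{2q-s,q}(I^s\wedge MGL)(k)$ lift uniquely to the cover $f_q$. Multiplying them by the section gives maps
\[
\bigoplus_{0<q<N}C_q^s\otimes H\to\pi_{*,*}\bigl(W(I^s\wedge MGL)/p^m\bigr)(k).
\]
These maps respect the slice filtration and are isomorphisms on slices, so they are isomorphisms. They also commute with the differential in $s$. Hence $p^t$ annihilates the $E_2$-term of the spectral sequence of the tower $W(I^\bullet)/p^m$.

For $x\in\pi_{*,*}(W\mS/p^m)(k)$, the element $p^{s_0t}x$ therefore lifts to $W(I^{s_0})/p^m$. By Lemma~\ref{lem:null}, $p^{m-1}x=0$. So the group $G=\pi_{*,*}(W\mS)(k)$ satisfies $p^{m-1}G\subset p^mG$. Some power of $p$ annihilates $G$, hence $p^{m-1}G=0$.

An arbitrary $k$ satisfies the hypothesis of Lemma~\ref{lem:split} after a separable extension of degree $d$ dividing $2(p-1)p^{m-1}$. Restriction followed by transfer is multiplication by some $\beta\in GW(k)$ of rank $d$, and $h\beta=dh$. So $p^{2m}h$ annihilates $\pi_{*,*}(W\mS)(k)$.
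\end{proof}

\section{The Witt part at the prime 2}\label{sec:witt}

In this section spectra are $2$-local. Since $2=h+\omega$, it remains to find a small power of $\omega$ that annihilates $\pi_n(f_1\mS)_*$. We begin over $\R$.

Equivariant Betti realization sends $MGL$ to $MU_\R$, and $I$ to the fiber $I_\R$ of its unit. It sends $\Sigma^{n+b,b}\mS$ to $S^{n+b\sigma}$, and $[-1]$ to the Euler class $a_\sigma$ of the sign representation. Thus $\omega$ becomes a multiple of $a_\sigma$. It acts by $0$ on $MU_\R$-modules and by $2$ on geometric fixed points.

In the next two lemmas we use spectra with a (Borel) $C_2$-action. We write $\pi^h_\star$ for the $RO(C_2)$-graded homotopy groups of homotopy fixed points. We give $MU$ the trivial action and put $R=MU\wedge MU_\R$. In integer degrees $\pi^h_*MU=MU_*[[x]]/[2](x)$.

Let $\psi\colon MU\to MU$ be the ring map that sends the orientation $y$ to $[3](y)/3$. It acts on $MU_{2i}$ by $3^i$. Since $[3](x)=x$, it also acts by $3^i$ on $\pi^h_{2i}MU$ and on $\pi_{2i}MU^{tC_2}$.

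\begin{lemma}\label{lem:theta}
There are classes $g_i\in\pi^h_{2(2^i-1)}MU$, $i\ge1$, with the following properties. Their underlying classes $w_i$ are polynomial generators of $MU_*$. The classes $\theta_i=a_\sigma g_i$ map to zero in $\pi^h_\star R$. The $MU$-module $Y=\bigotimes_{i\ge1}MU/\theta_i$, with tensor product over $MU$, is a retract of $R$.
\end{lemma}

\begin{proof}
The Borel construction on $\C P^\infty$ with complex conjugation is $BO(2)$. The map $MU^*BU(2)\to MU^*BO(2)$ is onto \cite{Wil}, and its source is a power series ring on $x=c_1(\det)$ and $z=c_2$. So the transfer of $y\in MU^2(\C P^\infty)$ can be written as $\tr(y)=\sum_lG_lz^l$ with $G_l\in\pi^h_{4l-2}MU$.

Let $\bar y$ be the Real orientation of $MU_\R$. The classes $z^l$ and $\bar yz^l$ form a topological basis of the equivariant $R$-cohomology of $\C P^\infty$ over $\pi^h_\star R$, because their underlying classes form a basis. Since $a_\sigma\tr(y)=0$, every $a_\sigma G_l$ vanishes in $\pi^h_\star R$. Put $g_i=G_{2^{i-1}}$. The underlying classes of $\tr(y)$ and $z$ are $y+[-1](y)$ and $y\cdot[-1](y)$. Modulo decomposables, the part of the formal group law with coefficients in $MU_{2(2^i-1)}$ is a generator times $((y+y')^{2^i}-y^{2^i}-y'^{2^i})/2$. So the coefficient of $y^{2^i}$ in $y+[-1](y)$ is a generator, and hence so is $w_i$.

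Choose unital module maps $MU/\theta_i\to R$, and let $\gamma$ generate $C_2$. The cofiber of $a_\sigma\colon S^{-\sigma}\to S^0$ is $C_{2+}$. So the top cell of $MU/\theta_i$ gives an underlying class $t_i\in MU_*MU$ with $t_i+\gamma t_i=w_i$. Reducing this equation modulo $2$ and decomposables shows that $t_i$ is indecomposable in
\[
MU_*MU/(2,MU_{>0})=H_*(MU;\F_2).
\]
The other polynomial generators of this ring are the images of the classes $x_l\in\pi_{l(1+\sigma)}MU_\R$ with $l+1$ not a power of $2$. The norm of $t_i$ is an equivariant class of $R$ with image $t_i^2$. Multiply $Y\to R$ by all monomials in these $x_l$ and these norms. This gives a map from a sum of suspensions of $Y$ to $R$, which is an underlying equivalence by Nakayama's lemma.
\end{proof}

\begin{lemma}\label{lem:scalar}
Let $j\ge0$ and $b\in\Z$. Let $Z$ be either the homotopy orbits or the geometric fixed points of $\Sigma^{-b\sigma}I_\R^j$. If $d\ge1$ and $t+b<2^{d+2}-3$, then
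\[
\omega^{2d+2}\bigl(\psi-3^{\lceil t/2\rceil}\bigr)=0\quad\text{on }MU_tZ.
\]
\end{lemma}

\begin{proof}
The geometric fixed points are $I_{MO}^j$, and $MU\wedge I_{MO}^\bullet$ is a mod $2$ Adams tower for $MU$. Its spectral sequence converges and collapses at $E_2$. So an element in the kernel of $MU_*I_{MO}^j\to MU_*$ already dies in $MU_*I_{MO}^{j-1}$. It then comes from an $MO$-module and is annihilated by $2=\omega$. This proves the claim for geometric fixed points. We turn to homotopy orbits.

\emph{Step 1: the case $j=0$.} Let $M$ be the $\pi^h_\star MU$-module with components $M_{t,b}=\pi_t(\Sigma^{-b\sigma}MU)_{hC_2}=MU_t(\R P^\infty_{-b})$. Split it as $M^{ev}\oplus M^{odd}$ by the parity of $t$. By the Thom isomorphism we need only know the $MU$-homology of $\R P^\infty_+$ and of $\R P^\infty$. The part $M^{ev}$ comes from the bottom cell and occurs only for even $b$, so $a_\sigma M^{ev}=0$. The skeletal filtration of $M^{odd}$ has quotients $MU_*/2$, on which $g_i$ acts by $w_i$. The homotopy fixed points of $\Sigma^{-b\sigma}MU$ have no odd homotopy, so $\pi_{t+1}MU^{tC_2}\to M_{t,b}$ is onto for odd $t$. Hence $\omega(\psi-3^{\lceil t/2\rceil})=0$ on every $M_{t,b}$.

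\emph{Step 2: a smaller Adams tower.} Take the tensor product over $MU$, as filtered objects, of the towers of multiplication by $\theta_i$ on $MU$. Its $j$-th term is
\[
J^j=\operatorname*{hocolim}_{|\alpha|\ge j}\Sigma^{\deg\theta^\alpha}MU,
\]
where $\alpha$ runs over the exponents of monomials in the $\theta_i$. We have $J^0=MU$, and $J^j/J^{j+1}$ is a sum of suspensions of $Y$. After extending scalars to $R$, each factor tower has null transition maps and so splits. Hence $J^{j+1}\to J^j$ becomes null too. By Lemma~\ref{lem:theta}, $J^\bullet$ is thus an $R$-based Adams resolution of $MU$ in $MU$-modules. So is $MU\wedge I_\R^\bullet$, whose transition maps we call $\lambda$.

The comparison theorem for Adams resolutions gives maps between these towers in both directions. Their composite on $MU\wedge I_\R^j$ agrees with the identity after applying $\lambda$. The fiber of $\lambda$ is an $R$-module, on which $\omega=0$. So $\omega$ annihilates the cokernel of the map induced by $J^j\to MU\wedge I_\R^j$ on the homotopy groups of homotopy orbits.

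\emph{Step 3: generators.} The underlying degree of $\theta_{d+1}$ is $2^{d+2}-3$. In our range of degrees, all classes therefore come from the tower formed with $\theta_1,\dots,\theta_d$ alone. For that tower, the spectral sequence of the homotopy colimit computes the homotopy of the orbits from
\[
\Tor_i^{\Z[y_1,\dots,y_d]}\bigl((y_1,\dots,y_d)^j,M\bigr),\qquad y_l\mapsto\theta_l.
\]
The ideal $(y_1,\dots,y_d)^j$ has a free resolution of length less than $d$ by matrices of linear forms. The differential computing $\Tor$ is therefore $a_\sigma\partial$, where $\partial$ is the differential for $y_l\mapsto g_l$. On $M^{odd}$, the differential $\partial$ is exact in positive degrees, because $MU_*/2$ is free over $\F_2[w_1,\dots,w_d]$. If $a_\sigma\partial c=0$ there, then $a_\sigma c=\partial c'$ for some $c'$, and $a_\sigma^2c=a_\sigma\partial c'$. Since also $a_\sigma M^{ev}=0$, the class $a_\sigma^2$ annihilates $\Tor_i$ for $i>0$.

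Let $e_\alpha\in\pi^h_\star(MU\wedge I_\R^{|\alpha|})$ be the image of the generator at the vertex $\alpha$ of $J^{|\alpha|}$. With Step 2, we conclude that $\omega^{2d+1}MU_tZ\subset\sum_{|\alpha|=j}e_\alpha M$.

\emph{Step 4: the action of $\psi$.} Write $\deg e_\alpha=2n_\alpha-|\alpha|\sigma$ and put $\delta_\alpha=\psi e_\alpha-3^{n_\alpha}e_\alpha$. We claim that $\omega$ and all the $\theta_i$ annihilate $\delta_\alpha$. We have $\delta_0=0$. If $\theta^\alpha=\theta_i\theta^\beta$, then $\lambda e_\alpha=\theta_ie_\beta$. Hence $\lambda\delta_\alpha=3^{2^i-1}\theta_i\delta_\beta$, which is zero by induction. So $\delta_\alpha$ comes from an $R$-module, and the claim follows. By Step 1 and the multiplicativity of $\psi$, the operator $\omega(\psi-3^{\lceil t/2\rceil})$ vanishes on the part of $e_\alpha M$ lying in $MU_tZ$. Step 3 completes the proof.
\end{proof}

A hat will denote $(2,\eta)$-completion. Since $\eta^N=0$ on $Q_N$, Lemma~\ref{lem:tail}(2) gives $\widehat\mS=\operatorname{holim}_{N,m}Q_{N,m}$.

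\begin{lemma}\label{lem:reals}
For $n\ge1$ there is $c=O(\log^4(n+1))$ such that $\omega^c$ annihilates $\pi_n(\widehat\mS)_*(\R)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tail}(2), the map $\eta\colon\pi_n(\widehat\mS)_{b-1}(\R)\to\pi_n(\widehat\mS)_b(\R)$ is onto for $b\ge3n+2$. So we may assume $b\le3n+1$. Put $j=\max(0,b-n)$. The slices of $MGL$ and Lemma~\ref{lem:tail}(1) show that $\pi_{a,w}(MGL)(\R)=0$ for $a<2w$. Hence $\pi_{n+b,b}(\widehat{I^j})(\R)\to\pi_{n+b,b}(\widehat\mS)(\R)$ is onto.

By \cite{BGI}, realization identifies $\pi_{a,w}(\widehat\mS)(\R)$ with the $2$-completed $C_2$-equivariant stem when $a-2w\ge-3$. For each cell of $I^j$, the bidegree $(n+b,b)$ corresponds to $a-2w=n-b+j\ge0$. Only finitely many cells matter on either side, by connectivity. The five lemma therefore embeds $\pi_{n+b,b}(\widehat{I^j})(\R)$ in $\pi^{C_2}_{n+b\sigma}(I_\R^j)\otimes\Z_2$. By isotropy separation, it suffices to bound $\pi_nZ$ for the two spectra $Z$ of Lemma~\ref{lem:scalar}.

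Let $\ell$ be minimal with $2^\ell>4n+1$. Applying $\psi$ to every factor $MU$ gives a self-map of the Adams--Novikov resolution of $Z$. It covers the identity, so it induces the identity on $\Ext$. On $MU_{2i}MU$ it is multiplication by $3^i$. Lemma~\ref{lem:scalar} now shows that, for $s\le\ell$ and $t=n+s$, the group $\Ext^{s,t}(MU_*Z)$ is annihilated by $\omega^{O(\ell)}(3^{\lceil t/2\rceil}-1)$. As $t\ge1$, the last factor has $2$-adic valuation $O(\ell)$. Using $2\omega=\omega^2$, we get
\[
\omega^{O(\ell^2)}\pi_nZ\subset F_{MU}^{\ell+1}\pi_nZ.
\]
The geometric fixed points are connective, the orbits are $(-b)$-connective, and $n,n+b<2^\ell$. So Theorem~\ref{thm:top} applies and finishes the proof.
\end{proof}

\begin{lemma}\label{lem:window}
Let $n\ge2$. There is $c=O(\log^4n)$ such that $\omega^c$ annihilates the image of $\pi_n(f_1\mS)_*(k)$ in $\pi_n(W_N\mS)_*(k)$, for all $N$ and all $k$ of characteristic zero.
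\end{lemma}

\begin{proof}
Let $k_0$ be the field of real algebraic numbers. It has the same mod $2$ motivic cohomology as $\R$, so Lemma~\ref{lem:reals} holds for $k_0$. Let $c_0$ be an exponent as in that lemma for both $n$ and $n-1$.

Suppose first that $k\supset k_0$, and let $A\in\SH(k_0)$ be the direct image of $\mS_k$. For cellular $E$, the projection formula gives $\pi_{*,*}(A\wedge E)(k_0)=\pi_{*,*}(E)(k)$. For $E=H\Z/2$ this is $(K_*^M(k)/2)[\tau]$. Symbols define a map $F_0\to A$, where $F_0$ is a sum of spheres $\Sigma^{-i,-i}\mS$ with $i\ge0$. We choose enough symbols to generate $K_*^M(k)/2$ over $K_*^M(k_0)/2=\F_2[\rho]$. The fiber $F$ of this map satisfies $\pi_{*,*}(F\wedge H\Z/2)(k_0)=P[\tau]$. Here $P$ is the module of relations, which is graded and free over $\F_2[\rho]$.

Write $E^\flat=\operatorname{holim}_{N,m}(E\wedge Q_{N,m})$. A homogeneous basis of $P$ lifts to $\pi_0(F^\flat)_*(k_0)$. Indeed, the obstructions lie in the groups $\pi_{-1}(F\wedge\Sigma^{2q-s,q}H\Z/2)_*(k_0)$ with $s\le q$, which vanish. We obtain a map $F_1\to F^\flat$ from a second sum of spheres $\Sigma^{-i,-i}\mS$, $i\ge0$. The $Q_N$ form a tower of commutative rings, so we get compatible $Q_N$-linear maps $F_1\wedge Q_N\to(F\wedge Q_N)^\wedge_2$. These are isomorphisms on $\pi_{*,*}(-)(k_0)$ after tensoring over $Q_N$ with $H\Z/2$. By the slice filtration, the same holds after tensoring with $Q_{N,m}$. Thus there is an exact sequence
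\[
\pi_n(F_0^\flat)_b(k_0)\to\pi_n(A^\flat)_b(k_0)\to\pi_{n-1}(F_1^\flat)_b(k_0).
\]

The outer terms are computed from towers of direct sums of the finite groups $\pi_l(Q_{N,m})_{b+i}(k_0)$. For fixed $N$ these groups vanish unless $b+i<N$, so only finitely many $i$ occur. The towers of sums therefore satisfy the Mittag-Leffler condition. Their stable images are sums of quotients of the groups $\pi_l(\widehat\mS)_{b+i}(k_0)$. So $\omega^{c_0}$ annihilates the outer terms, and $\omega^{2c_0}$ annihilates the middle one.

Now let $x\in\pi_n(f_1\mS)_b(k)$. We have shown that $\omega^{2c_0}x$ dies in $Q_{N,m}$ for every $m$. The cofiber of $W_N\mS/2^m\to Q_{N,m}$ is $H\Z/2^m$, on which $\omega=0$. So $\omega^{2c_0+1}x$ dies in $W_N\mS/2^m$. Taking $m$ large, we see that its image $y$ in $\pi_n(W_N\mS)_b(k)$ is zero.

For general $k$, the element $y$ thus vanishes over every residue field of $k\otimes_\Q k_0$. By continuity it vanishes over $k\otimes_\Q K$ for some number field $K\subset k_0$. Choose $a\in K$ negative at exactly one real place, and put $\beta=\tr_{K/\Q}(1-\langle a\rangle)\in GW(\Q)$. By the projection formula, $\beta y=0$. Both $\beta$ and $\omega$ have rank $0$ and signature $2$. The torsion of $GW(\Q)$ has exponent $4$, so $4\beta=4\omega=\omega^3$. Hence $\omega^3y=0$.
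\end{proof}

\begin{lemma}\label{lem:kw}
Let $n\ge1$, $\kappa=9^{\lceil n/4\rceil}-1$ and $\operatorname{char}k=0$. Then $\kappa^2$ annihilates the map $\pi_n(f_{5n+5}\mS)_*(k)\to\pi_n(f_{3n+5}\mS)_*(k)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tail}(3) we may replace $\mS$ by $\mS[\eta^{-1}]$. By \cite[Theorem 1.1]{BH20} there is a fiber sequence
\[
\mS[\eta^{-1}]\to kw\xrightarrow{\varphi}\Sigma^4kw.
\]
Here $\pi_*kw=\underline W[\beta]$ in each weight, with $|\beta|=4$, and $\varphi(w\beta^i)=(9^i-1)w\beta^{i-1}$ for $w\in W(k)$.

Let $HW$ be the bottom Postnikov layer of $kw$. By \cite[Theorem 17]{Bac17}, $\pi_0(f_0HW)_*$ consists of the powers of the fundamental ideal, so it embeds in $\pi_0(HW)_*$. By the same theorem, there is a map $f_0HW\to H\Z/2$ which is an isomorphism on $\pi_i$ for $i>0$. That map vanishes on $f_1HW$. By $\eta$-periodicity, $f_MHW\to f_{M-1}HW$ is therefore zero on $\pi_i$ for all $i>0$ and all $M$.

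So an element of $\pi_i(f_Mkw)_*(k)$ lifts past each Postnikov layer of $kw$ below degree $i$, at the cost of lowering $M$ by one. Also $\pi_i(f_{M'}(kw_{\ge i}))_*$ embeds in $\pi_i(kw)_*$ for every $M'$. Hence, for $i\le n$, an element of $\pi_i(f_Mkw)_*(k)$ that dies in $kw$ already dies in $f_{M-n}kw$.

Take $M=5n+5$ and $y\in\pi_n(f_M(\mS[\eta^{-1}]))_*(k)$. Its image in $kw$ lies in the kernel of $\varphi$, so it is annihilated by $\kappa$. Thus in $f_{M-n}$ the element $\kappa y$ is the boundary of some $z\in\pi_{n+1}(f_{M-n}\Sigma^4kw)_*(k)$. The element $\kappa z-\varphi(\beta z)$ dies in $\Sigma^4kw$, hence in $f_{M-2n}\Sigma^4kw$. Taking boundaries, $\kappa^2y$ dies in $f_{M-2n}$.
\end{proof}

\begin{theorem}\label{thm:two}
Let $n\ge1$. There is $r=O(\log^4(n+1))$ such that $2^r$ annihilates $\pi_n(f_1\mS_{(2)})_*(k)$ for every field $k$.
\end{theorem}

\begin{proof}
We have $2^r=2^{r-1}h+\omega^r$, and Theorem~\ref{thm:hyp} deals with the first term. In positive characteristic $\omega^2=0$. In characteristic zero, combine Lemma~\ref{lem:window} for $N=5n+5$ with Lemma~\ref{lem:kw}, noting that $v_2(\kappa)=O(\log(n+1))$. For $n=1$, Lemma~\ref{lem:window} is not needed, because a fixed power of $2$ annihilates $W_{10}\mS$.
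\end{proof}

\section{Homotopy sheaves of $\mS$}\label{sec:main}

\begin{theorem}[integral motivic Serre finiteness]\label{thm:main}
For $n\ge1$ there is a least positive integer $\ee(n)$ that annihilates the kernel and the cokernel of $u_n\colon\pi_n(\mS_k)_*\to\pi_n(H\Z)_*$ for every field $k$. Moreover:
\begin{enumerate}
\item $p$ divides $\ee(n)$ if and only if $p\le n+2$, and $v_p(\ee(n))\le1$ if $n<p(p-2)$;
\item $v_p(\ee(n))=O((1+\log_pn)^4)$;
\item $\log\ee(n)=\sum_{p\le n+2}\log p+O(\sqrt n)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We localize at $p$ and use the exact sequence
\[
\pi_n(f_1\mS)_*\to\pi_n(\mS)_*\xrightarrow{u_n}\pi_n(H\Z)_*\to\pi_{n-1}(f_1\mS)_*.
\]

\emph{The bound at each prime.} On the cokernel of $u_n$ we have $h=2$, so Theorem~\ref{thm:hyp} gives the bound in (2) for the cokernel. For the kernel at $p=2$ use Theorem~\ref{thm:two}. For odd $p$ write $\mS=\mS^+\oplus\mS^-$. On $\mS^+$ we have $h=2$, and Theorem~\ref{thm:hyp} applies again. For the minus part, $f_1\mS^-=\mS^-$, and $\pi_n(\mS^-)_b(k)\cong W(k)\otimes\pi_nS_{(p)}$ by \cite{Bac18} and \cite[Theorem 8.1]{BH20}. Both sides vanish in positive characteristic. Corollary~\ref{cor:stems} gives the required bound.

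\emph{Large primes.} Let $n<p(p-2)$, so that $p$ is odd. Classically, $\pi_nS_{(p)}$ is then annihilated by $p$, and it is zero if $p>n+2$. This settles the minus part, and we pass to the plus part. By Theorem~\ref{thm:known}, the slice $s_q\mS$ has connectivity at least $q(p-2)/(p-1)$, and it vanishes unless $p-1$ divides $q$. Together with Lemma~\ref{lem:tail}(3), this shows that $f_{j(p-1)}\mS^+$ is $j(p-2)$-connective. In particular $f_1\mS^+=f_{p-1}\mS^+$ is $(p-2)$-connective. So $u_n$ is a $p$-local isomorphism for $p>n+2$. This proves that $\ee(n)$ exists and satisfies (2).

Put $N=p(p-1)$. As $f_N\mS^+$ is $(n+1)$-connective, the bound $v_p(\ee(n))\le1$ will follow if $p$ annihilates $\pi_{*,*}(W_N\mS^+)(k)$. By a transfer of degree prime to $p$, we may assume that Lemma~\ref{lem:split} applies with $m=1$. The nonzero slices of $W_N\mS$ are $\Sigma^{2q-1,q}H\Z/p$ for $q=j(p-1)$, $0<j<p$. By connectivity, $\pi_{2q-1,q}(f_qW_N\mS)(k)=\Z/p$. A generator extends to a map $\Sigma^{2q-1,q}\mS/p\to f_qW_N\mS$. By Lemma~\ref{lem:split}, its composite to the $q$-th slice is onto on $\pi_{*,*}(-)(k)$. The images of these maps therefore generate $\pi_{*,*}(W_N\mS)(k)$, and they are annihilated by $p$.

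\emph{The lower bound.} Let $p\le n+2$, $k=\C$ and $b=2p-3-n$. There is a class $\alpha\in\pi_{2p-3,p-1}(f_1\mS)(k)$ of order $p$ with nonzero image in the first slice $s_{p-1}\mS=\Sigma^{2p-3,p-1}H\Z/p$. For $p=2$ take $\eta$; for odd $p$ use the connectivity estimate above. Extend $\alpha$ over $\Sigma^{2p-3,p-1}\mS/p^2$ and evaluate on the class $\tau^{n+2-p}$ of Lemma~\ref{lem:split}. This gives $y\in\pi_{2p-3,b}(f_1\mS)(k)$ with nonzero image in the first slice.

The group $\pi_{2p-2,b}(H\Z)(k)$ is $p$-divisible, because mod $p$ motivic cohomology vanishes in negative degrees. So $y$ is not a boundary, and its image in $\pi_n(\mS)_b(k)$ is a nonzero element of the kernel of $u_n$. This completes the proof of (1).

\emph{Asymptotics.} By (1) and (2),
\[
0\le\log\ee(n)-\sum_{p\le n+2}\log p\le C\sum_{p\le\sqrt n+2}(1+\log_pn)^4\log p.
\]
The primes $p\le n^{1/4}$ contribute $O(n^{1/4}\log^4n)$. For the others $\log_pn\le4$, so they contribute $O(\sqrt n)$ by Chebyshev's estimate. This proves (3).
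\end{proof}

\begin{corollary}
We have $\log\ee(n)\sim n$. For every field $k$, the integer $\ee(n)$ annihilates $\pi_n(\mS_k^-)_*$, and $\ee(a-b)$ annihilates $\pi^{\A^1}_{a,b}(\mS_k)$ for $a>b\ge0$.
\end{corollary}

\begin{proof}
The first claim follows from the prime number theorem. The sheaves in the second claim lie in the kernel of the Hurewicz map, since $H\Z^-=0$ and $\pi_{a,b}(H\Z)=0$ for $a>b\ge0$.
\end{proof}

\begin{remark}
By \cite{Lev14}, the exponent of $\pi_nS$ divides $\ee(n)$. The image of $J$ then gives $v_p(\ee(n))\ge\log_pn-O(1)$ for infinitely many $n$. So Theorem~\ref{thm:main}(2) is optimal up to the power of the logarithm. Replacing the fourth power by the first would give a logarithmic bound for the classical stable stems, which our argument does not reach.
\end{remark}

\end{document}
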